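\documentclass{amsart}
\usepackage{amssymb, amsmath, amsthm}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\WP}{\mathcal{W}}
\newcommand{\Po}{\operatorname{Po}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\dep}{\operatorname{dep}}
\newcommand{\Sol}{\operatorname{Sol}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\absorbs}{\trianglelefteq}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title[Thresholds of Tractable Random Constraint Problems]
{The Satisfiability Threshold of Every Tractable Random Constraint Satisfaction Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We locate the satisfiability threshold of random instances of every finite
constraint language on the polynomial side of the Bulatov--Zhuk dichotomy.
The domain, the arities and the distribution of the constraints are arbitrary.
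The threshold is the value of an explicit variational problem in finite dimension.
Above it, the probability of satisfiability tends to zero.
Below it, this probability stays bounded away from zero.

The formula shows that two obstructions account for all these transitions:
long chains of implications, as in $2$-SAT and bipartiteness,
and overdetermined linear systems modulo a prime, as in Xor-SAT.
The proof combines the cavity method with the absorption theory of finite algebras.
\end{abstract}

\maketitle

\section{Introduction}

A random Constraint Satisfaction Problem (CSP) is obtained by placing about $cn$
random constraints on $n$ variables. As the density $c$ grows, solutions disappear,
and the first question is at which density they do.
The answer has so far been worked out one family of constraints at a time.

Worst-case complexity, in contrast, has a general theory.
Bulatov~\cite{Bu17} and Zhuk~\cite{Zh20} proved that every finite constraint language
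is either NP-complete or solvable in polynomial time,
and that an algebraic condition separates the two cases.
We show that the same condition yields the satisfiability threshold.

\subsection{Related Works}

The threshold of random $2$-SAT was found by Chv\'atal and Reed~\cite{CR92}
and by Goerdt~\cite{Go96}. The transitions of $2$-Xor-SAT and of bipartiteness
are described in~\cite{DR11, PY10}.
De Panafieu and Ravelomanana~\cite{PR15} looked for a common framework
for tractable problems of this kind. Their inhomogeneous multigraphs cover
these last two examples and quantified $2$-Xor formulas, including the critical window.
In those problems the value of one variable determines its whole component,
and the transition is the birth of the complex components.

For $k$-Xor-SAT with $k \geq 3$ the mechanism is different:
satisfiability is lost when a subsystem has more equations than
unknowns~\cite{DM02, DGM10, PS16}.
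Ayre, Coja-Oghlan, Gao and M\"uller~\cite{ACGM20} extended this to finite fields.
Gao and Morrison~\cite{GM26} treated principal rings and a family of nonprincipal ones,
and asked for the threshold over a general finite commutative ring.

Random problems with an arbitrary distribution of constraints were introduced by
Molloy~\cite{Mo03} and, for Boolean variables, by Creignou and Daud\'e~\cite{CD03}.
Much of the work on them concerns the sharpness of the transition
(see~\cite{HM08}) rather than its location.
On the NP-complete side, the threshold of $k$-SAT was recently shown to exist by
Carenini~\cite{Ca26}, characterized by Panchenko~\cite{Pa26},
and computed by Achlioptas and Vorobyev~\cite{AV26}.
We know of no earlier result that locates the threshold under the sole
assumption of tractability.

\subsection{Our Work}

We attach to every distribution of constraints a density $c_*$, defined from the fixed
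points of Warning Propagation. A fixed point gives each variable a list of values.
We require that it can be computed locally, that chains of implications between the
lists are at most critical, and that the linear equations implied by the constraints
contain no overdetermined subsystem.
Then $c_*$ is the supremum of the densities at which such a fixed point exists.
We prove that $c_*$ bounds the threshold from above for every language,
and is equal to it for every tractable language.

Tractable languages may nest disjunctions and linear equations over several levels,
which is why the algorithms of~\cite{Bu17, Zh20} are intricate.
Our main step, Theorem~\ref{th:det}, is deterministic. It says that in a sufficiently
sparse instance, only the equations visible on the lists themselves matter.
Its proof relies on the absorption theory of Barto and Kozik~\cite{BK12},
and does not use the dichotomy theorem.

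Section~\ref{sec:model} presents the model and the main theorem.
Section~\ref{sec:applications} evaluates the formula on the classical examples.
Section~\ref{sec:proof} contains the proof: first the algebra, then two tools on
random instances, and finally the two sides of the threshold.

\section{Model and Main Theorem} \label{sec:model}

Let $D$ be a set of $q \geq 2$ values and $\Gamma$ a finite set of relations on $D$,
of arities at most $r$. Let $\mu$ be a probability distribution with support $\Gamma$
and mean arity $\bar r$.
The random instance $G(n,c)$ has $n$ variables and $\Po(cn)$ independent constraints.
Each constraint $a$ applies a relation $R_a$ of law $\mu$ to a uniform tuple of
variables, called its \emph{scope}.
The \emph{factor graph} has a node for each variable and each constraint,
and an edge for each position in a scope.
We write edges as pairs $xa$, although parallel edges may occur.
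An event holds \emph{whp} if its probability tends to $1$ as $n \to \infty$.

A \emph{polymorphism} of $\Gamma$ is an operation $f : D^k \to D$ that preserves each
relation of $\Gamma$ when applied coordinatewise.
It is \emph{idempotent} if $f(v,\ldots,v) = v$ for all $v$.
A subset of $D$ is \emph{closed} if all idempotent polymorphisms preserve it.
The language is \emph{Taylor} if it has an idempotent polymorphism
of arity at least $2$ such that
\[
  f(u,v,\ldots,v) = f(v,u,v,\ldots,v) = \cdots = f(v,\ldots,v,u)
  \quad \text{for all } u, v.
\]
Restricting a language to a minimal image of a unary polymorphism (its core) changes
the satisfiability of no instance. After this restriction, a language that is not Taylor
is NP-complete~\cite{BJK05, MM08}, and a Taylor language is solvable in polynomial
time~\cite{Bu17, Zh20}. Taylor languages therefore cover all tractable problems,
unless $\mathrm{P} = \mathrm{NP}$.

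\subparagraph*{Lists.}

A \emph{labelling} of an instance puts a subset of $D$, called a \emph{message},
on each directed edge, according to the rules of Warning Propagation:
\[
  M_{x \to a} = \bigcap_{b \neq a} M_{b \to x}, \qquad
  M_{a \to x} = \{ \sigma_x \mid \sigma \in R_a,\
     \sigma_y \in M_{y \to a} \text{ for all } y \neq x \}.
\]
An empty intersection equals $D$.
The \emph{list} $L_x$ is the intersection of all the messages received by $x$.
The relation $R_a^L = R_a \cap \prod_x L_x$ projects onto the list of each of its variables.

The local limit of $G(n,c)$ is a Galton--Watson tree $\TT$.
Each variable has $\Po(c \bar r)$ child constraints. With probability $\mu(R)/\bar r$,
such a constraint has relation $R$ and its parent in a given position;
its other variables are new. Depth is counted in constraints.
Given a law $\pi$ on subsets of $D$, let $\hat\pi$ be the law of the message that a child
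constraint sends upward when it receives independent messages of law $\pi$.
Let $\WP_c(\pi)$ be the law of the intersection of $\Po(c \bar r)$ independent sets
of law $\hat\pi$. A \emph{fixed point} is a law $\pi$ on nonempty closed sets with
\[
  \WP_c(\pi) = \pi.
\]
It defines a random labelling of $\TT$ in which, for each $\ell$,
the variables at depth $\ell$ send upward independent messages of law $\pi$.
We call it the \emph{labelled tree}.
Let $d_\ell(\pi)$ be the probability that two independent draws of these messages,
on the same tree, give different lists to the root.
This sequence is nonincreasing, and is obtained by iterating the recursion on pairs of sets.
We say that $\pi$ is \emph{local} if $d_\ell(\pi) \to 0$.
Equivalently, the labelling is a function of $\TT$;
this is the endogeny of Aldous and Bandyopadhyay~\cite{AB05}.

\subparagraph*{Live paths.}

A \emph{path} of length $j \geq 1$ is a non-backtracking walk
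$x_0 a_1 x_1 \cdots a_j x_j$ between two variables.
Its \emph{relation} is the set of pairs of values of $(x_0, x_j)$ allowed by
$a_1, \ldots, a_j$ and by the messages that the inner nodes receive along their other edges.
It is a composition of one binary relation for each inner node.
The path is \emph{live} if its relation is not a Cartesian product.
Subpaths of live paths are live. Define
\[
  \rho(\pi) = \limsup_{j \to \infty}
  \bigl( \EE\, \#\{\text{live paths of length $j$ from the root of the labelled tree}\}
  \bigr)^{1/j}.
\]
This is the spectral radius of a finite nonnegative matrix,
indexed by the two messages on the current edge and the relation composed so far.

\subparagraph*{Linear dependencies.}

Fix a prime $p \leq q$. For an edge $e = xa$, let $V_e$ be the vector space of all
functions $L_x \to \ZZ_p$, modulo constants.
A \emph{flow} is a family $(\varphi_e) \in \prod_e V_e$. It is \emph{balanced}
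\begin{itemize}
\item at a variable $x$ if $\sum_{e \ni x} \varphi_e$ is constant on $L_x$,
\item at a constraint $a$ if $\sum_{x} \varphi_{xa}(\sigma_x)$ is constant
  for $\sigma \in R_a^L$.
\end{itemize}
Let $E_v \subseteq \prod_{e \ni v} V_e$ be the space of families balanced at the node $v$.
Thus $E_a$ is the space of linear equations implied by $a$.
A \emph{dependency} is a flow balanced at all nodes,
and $\dep_p(G)$ is the dimension of the space of dependencies.

A \emph{typical variable} has $\Po(c \bar r)$ half-edges, which receive independent
messages of law $\hat\pi$. A \emph{typical constraint} has a relation of law $\mu$ and
receives independent messages of law $\pi$.
Both compute their outgoing messages by the rules above.
The \emph{type} $\theta$ of a half-edge $h$ records whether its node is a variable,
the message received and the message sent. It determines $V_h$.
The type of the other half of the edge is denoted by $\bar\theta$.

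Let $\nu = (\nu_\theta)$ assign to each type a law on subspaces of the corresponding space.
Give each half-edge $h$ of a typical node $v$ an independent subspace $U_h$,
of law $\nu_\theta$ if $h$ has type $\theta$, and put
\[
  Z_v = E_v \cap \prod_h U_h, \qquad
  U'_h = \pr_h \Bigl( E_v \cap \bigl( V_h \times \prod_{h' \neq h} U_{h'} \bigr) \Bigr).
\]
We call $\nu$ a \emph{linear fixed point} if, for each $\theta$, the space $U'_h$ sent
along a typical half-edge of type $\theta$ has law $\nu_{\bar\theta}$.
Here nodes are biased by their number of half-edges of type $\theta$.
With $x$ a typical variable and $a$ a typical constraint, the \emph{excess} of $\nu$ is
\[
  \Phi(\nu) = \EE \dim Z_x
  + c\, \EE \Bigl[ \dim Z_a - \sum_{h} \dim \pr_h Z_a \Bigr].
\]
A fixed point $\pi$ is \emph{admissible} if it is local, $\rho(\pi) \leq 1$,
and $\Phi(\nu) \leq 0$ for every prime $p \leq q$ and every linear fixed point $\nu$.

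\begin{theorem} \label{th:main}
Let $c_* \in [0, \infty]$ be the supremum of the densities $c > 0$ at which an admissible
fixed point exists, with $c_* = 0$ if there is none.
\begin{enumerate}
\item[(i)] For every language $\Gamma$ and every $c > c_*$,
\[
  \lim_{n \to \infty} \PP\bigl( G(n,c) \text{ is satisfiable} \bigr) = 0.
\]
\item[(ii)] If $\Gamma$ is Taylor, then for every $c < c_*$,
\[
  \liminf_{n \to \infty} \PP\bigl( G(n,c) \text{ is satisfiable} \bigr) > 0.
\]
\end{enumerate}
\end{theorem}

\noindent \textbf{Remarks.}
\begin{enumerate}
\item Both $\pi$ and $\nu$ range over sets of finite dimension.
No symmetry or convexity is required of $\mu$.
\item The lower limit in (ii) need not be $1$, as bipartiteness shows~\cite{PY10}.
For models whose transition is sharp, Theorem~\ref{th:main} places it at $c_*$.
\item By monotonicity, the theorem also holds with exactly $\lfloor cn \rfloor$ constraints.
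\item Part (ii) fails without the Taylor assumption: for $3$-SAT, $c_* = \infty$.
\end{enumerate}

\section{Applications} \label{sec:applications}

\subsection{Languages with a Single Fixed Point}

The support of a fixed point $\pi$ is closed under intersection,
so it has a least element $S$, which is contained in every message.
Feeding $S$ to all the inputs of a constraint shows that each relation,
restricted to $S$, projects onto $S$ in every position.
Suppose that $D$ has this property and that no other nonempty set does.
Then the only fixed point is the point mass at $D$, which is local.
Moreover $\rho(\pi) = c \rho_1$, where $\rho_1$ depends only on $\mu$. Hence
\[
  c_* = \sup \{ c \leq 1/\rho_1 \mid \Phi(\nu) \leq 0
    \text{ for all linear fixed points } \nu \}.
\]

\subsection{Two Variables per Clause}

In $2$-SAT, a path is live when each inner variable occurs with opposite signs,
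so $\rho_1 = 1$. A clause implies no linear equation, so $c_* = 1$, as in~\cite{CR92, Go96}.

Suppose now that the relations are graphs of permutations of $D$ with no common fixed point.
This covers bipartiteness and the quantified $2$-Xor formulas of~\cite{PR15}.
The set $S$ above has at least two elements, so all paths are live and $\rho(\pi) = 2c$
for every fixed point. When $c < 1/2$ the tree is finite, and the point mass at $D$
is admissible. Therefore $c_* = 1/2$.

\subsection{Linear Equations}

In $k$-Xor-SAT with $k \geq 3$, no path is live and each $V_e$ has dimension $1$.
Let $y$ be the probability that a variable sends a nonzero space. Then
\[
  y = 1 - e^{-k c y^{k-1}}, \qquad \Phi = k c y^{k-1} - y - (k-1) c y^k,
\]
and the condition $\Phi \leq 0$ gives the threshold of~\cite{DM02, DGM10, PS16}.
Linear equations over any finite ring have the polymorphism $u - v + w$,
so they are Taylor~\cite{MM08} and Theorem~\ref{th:main} applies to them as well.

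\section{Proof of Theorem~\ref{th:main}} \label{sec:proof}

\subsection{Properties of Taylor Algebras}

In this subsection and the next, $\Gamma$ is Taylor.
By the cyclic term theorem of~\cite{BK12}, it has an idempotent polymorphism $f$
of prime arity $m > q$ that is invariant under cyclic shifts of its arguments.
An \emph{algebra} will be a finite nonempty set with an idempotent cyclic operation
$f$ of arity $m$. Nonempty relations of $\Gamma$ and nonempty closed sets are algebras.
So is $\ZZ_p$ for $p \neq m$, with $f$ the average.
A \emph{term} is a composition of copies of $f$.

A subalgebra $B$ \emph{absorbs} $A$, written $B \absorbs A$, if some term takes its value
in $B$ whenever all its arguments lie in $A$ and all but one lie in $B$.
An algebra is \emph{absorption-free} if no proper subalgebra absorbs it.
We use the following facts.
\begin{enumerate}
\item[(F1)] Absorption is transitive and passes to homomorphic images.
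Quotients and finite products of absorption-free algebras are absorption-free.
Composing terms gives a single term $t$, of arity $N \geq 2$, that witnesses every
absorption between subalgebras of $D$. These facts are elementary;
see~\cite[Section~2]{BK12}.
\item[(F2)] (Absorption Theorem~\cite[Theorem~2.3]{BK12}.)
Let $A$ and $A'$ be absorption-free. A subalgebra of $A \times A'$ that is connected,
as a bipartite graph on $A \sqcup A'$, is equal to $A \times A'$.
\item[(F3)] (\cite{HM88, BKS15}.) If the diagonal of $C^2$ is a class of a congruence
of $C^2$, then $C$ is an abelian group on which $f = \sum_i \alpha_i v_i$
for some endomorphisms $\alpha_i$.
\end{enumerate}
In (F3), cyclicity and idempotence force $\alpha_i = m^{-1}$.
Every subgroup then defines a congruence, so if $C$ is simple it is some $\ZZ_p$.
The subalgebras of $\ZZ_p^k$ are the affine subspaces.
Each term acts on $\ZZ_p$ as an affine combination, which has a nonzero coefficient.
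Hence $\ZZ_p$ is absorption-free, and
\begin{equation} \label{eq:const}
  \text{a homomorphism $A \to \ZZ_p$ that is constant on some $B \absorbs A$ is constant.}
\end{equation}

The next lemma is of a kind familiar from the work of Zhuk~\cite{Zh20}.
We include a proof. Simple algebras have at least two elements.

\begin{lemma} \label{th:minimal}
Let $A_1, \ldots, A_k$ be absorption-free, with $k \geq 2$.
Let $Z$ be a proper subalgebra of $\prod_i A_i$ that projects onto the product of any
$k-1$ factors. There are a simple algebra $C$ and surjective homomorphisms
$\varphi_i : A_i \to C$ such that either
\begin{itemize}
\item $C = \ZZ_p$ and $\sum_i \varphi_i(z_i)$ is constant on $Z$, or
\item $k = 2$, $C$ is not isomorphic to any $\ZZ_p$,
  and $\varphi_1(z_1) = \varphi_2(z_2)$ on $Z$.
\end{itemize}
\end{lemma}

\begin{proof}
Enlarge $Z$ to a maximal proper subalgebra.
By (F2), it is disconnected as a relation between $A_i$ and $\prod_{j \neq i} A_j$.
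Its components define a nontrivial common quotient of these two algebras,
which has a simple quotient $C_i$. By maximality,
\[
  Z = \{ z \mid \varphi_i(z_i) = \psi_i((z_j)_{j \neq i}) \}
\]
for two homomorphisms $\varphi_i, \psi_i$ onto $C_i$. This settles the case $k = 2$.

Let $k \geq 3$. Since the description holds for every $i$, the set $Z$ is the preimage of
a subalgebra $\bar Z \subseteq \prod_i C_i$ in which any $k-1$ coordinates are arbitrary
and determine the last one.
Fixing $k-2$ coordinates gives an isomorphism between the other two factors.
Fixing $k-3$ coordinates gives a homomorphism $C_1 \times C_2 \to C_3$ whose fibers are
graphs of isomorphisms. So (F3) applies, and all the $C_i$ are the same $\ZZ_p$.
Then $\bar Z$ is an affine hyperplane with nonzero coefficients,
which we include in the $\varphi_i$.
\end{proof}

\subsection{A Deterministic Criterion}

Consider a labelled instance. A \emph{piece} is a single edge or a live path.
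The \emph{weight} of a non-backtracking walk is the least number of consecutive pieces
into which it can be cut. The \emph{distance} between two nodes is the least number of
pieces in a chain that joins them, and \emph{balls} refer to this distance.
To \emph{trim} a walk is to remove one edge at each end that is a constraint.
If the trimmed walk is live or has no edge, the walk has weight at most $3$.

A subgraph $H$ of the factor graph is \emph{leafless} if it is nonempty and has minimum
degree at least $2$. Let $\beta(H)$ be its cyclomatic number.
Its weight $w(H)$ is the least number of pieces that partition its edges,
the inner nodes of each piece having degree $2$ in $H$.
A leafless graph splits into at most $3 \beta(H)$ \emph{segments},
that is, walks whose inner nodes have degree $2$. Put $K = 3N + 3r + 18$.

\begin{theorem} \label{th:det}
Let $G$ be a labelled instance of a Taylor language, with nonempty closed lists.
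Let $G_0$ be obtained from $G$ by deleting constraints. Suppose that, for some $s > 0$,
\begin{enumerate}
\item[(S1)] every leafless subgraph $H$ of $G$ with at most $2s$ edges has
  $w(H) > K \beta(H)$;
\item[(S2)] every ball of radius $K$ meets at most $s$ edges;
\item[(S3)] for every prime $p \leq q$, a flow that vanishes outside $G_0$ and is balanced
  outside some ball of radius $K$ is nonzero on at most $s$ edges.
\end{enumerate}
Then $G_0$ is satisfiable.
\end{theorem}

We assume these hypotheses until the end of the subsection, and take $G_0$ connected.
A cycle of weight at most $K$ lies in a ball of radius $K$, so (S1) and (S2) exclude it.
Passing to a subwalk adds at most $2$ to the weight. Therefore
\begin{equation} \label{eq:girth}
  \text{no non-backtracking walk of weight at most $K-2$ visits a node twice.}
\end{equation}

For sets $B = (B_x)$, put $R_a^B = R_a \cap \prod_x B_x$. The \emph{$B$-relation} of a path
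is the composition of the binary projections of the $R_a^B$ along it.
The $L$-relation of a path from $x$ to $y$ projects onto $L_x$ and $L_y$.
It is the relation of the path, restricted by the two messages that $x$ and $y$
send into the path. Hence
\begin{equation} \label{eq:dead}
  \text{the $L$-relation of a path that is not live is } L_x \times L_y.
\end{equation}

As in Kozik's work on local consistency~\cite{Ko21}, we use the universal covering tree
$\widetilde G$ of $G_0$. Its \emph{solutions} are required to respect the lists.
Any solution of a connected set of constraints extends to $\widetilde G$.
A \emph{condition} requires a variable $x$ of $\widetilde G$ to lie in some $C \absorbs L_x$.
A \emph{pin} fixes a variable to a value of its list.

\begin{lemma} \label{th:conflict}
In a minimal unsatisfiable family made of conditions and at most one pin,
any two members are joined in $\widetilde G$ by a walk of weight at most $3N$.
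\end{lemma}

\begin{proof}
The family is finite by compactness. Suppose it contains $N$ conditions.
For each of them, take a solution that satisfies all the other members.
Applying $t$ to these $N$ solutions satisfies the whole family, a contradiction.
So the family has at most $N$ members.

Take the walk between two members, and cut it at the point nearest to each other member.
This leaves fewer than $N$ parts. Suppose that a trimmed part is a path that is not live.
By minimality, the members on each side of it can be satisfied.
By~\eqref{eq:dead}, the two solutions can be joined along the path, a contradiction.
So each part has weight at most $3$.
\end{proof}

\begin{lemma} \label{th:reduction}
There are absorption-free algebras $B_x \absorbs L_x$ such that, for each constraint $a$
of $G_0$, the relation $R_a^B$ projects onto each $B_x$ of its scope.
A path of $G_0$ from $x$ to $y$ whose $B$-relation is not $B_x \times B_y$ is live.
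\end{lemma}

\begin{proof}
Choose a minimal family $B_x \absorbs L_x$, indexed by the variables of $G_0$,
such that $\widetilde G$ has a solution with every lift of every $x$ in $B_x$.
Under $t$, these solutions absorb the set of all solutions.
Their projection on a lift of $x$ therefore absorbs $L_x$.
It does not depend on the lift, so by minimality it is $B_x$.
This gives the claim on $R_a^B$.

Suppose that $C$ is a proper absorbing subalgebra of $B_x$. Then $C \absorbs L_x$.
By minimality, the conditions $B$ together with the condition $C$ at all lifts of $x$
are unsatisfiable. A minimal unsatisfiable subfamily imposes $C$ at two lifts at least.
Lemma~\ref{th:conflict} then contradicts~\eqref{eq:girth}.

Finally, the $B$-relation of a path absorbs its $L$-relation.
If the path is not live, then by~\eqref{eq:dead} it absorbs $B_x \times B_y$,
which is absorption-free.
\end{proof}

The relations $R_a^B$ may satisfy linear equations that the $R_a^L$ do not.
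The next lemma shows that this creates no new dependency.

\begin{lemma} \label{th:noflow}
Let $a$ be a constraint of $G_0$ and $p \leq q$ a prime.
For each edge $xb$ of $G_0$ with $b \neq a$, let $\varphi_{xb} : B_x \to \ZZ_p$ be a
homomorphism. Suppose that $\sum_x \varphi_{xb}$ is constant on $R_b^B$ for all $b \neq a$,
and that $\sum_b \varphi_{xb}$ is constant for all $x$ outside the scope of $a$.
Then every $\varphi_{xb}$ is constant.
\end{lemma}

\begin{proof}
Suppose that the set $F$ of edges with nonconstant $\varphi_e$ is not empty.

\emph{The set $F$ is large.}
Add to $F$ the edges from $a$ to those variables of its scope that meet $F$.
In the resulting graph only $a$ can have degree $1$.
Removing the pendant walk from $a$, if there is one, leaves a leafless graph $H$.
Cut its segments further at $a$, at the scope of $a$, and at the point where the pendant
walk was attached. This gives at most $3 \beta(H) + r + 2$ segments.
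Along a trimmed segment $x_0 a_1 \cdots a_j x_j$, the hypotheses make
$\varphi_{x_0 a_1} + \varphi_{x_j a_j}$ constant on the $B$-relation.
So this path is live, by Lemma~\ref{th:reduction}, and $w(H) \leq K \beta(H)$.
By (S1), $H$ has more than $2s$ edges.
By (S2), more than $s$ edges of $F$ do not meet the ball of radius $K$ around $a$.

\emph{Far from $a$, the homomorphisms extend to the lists.}
Call $x$ \emph{far} if its distance to $a$ exceeds $3N+1$.
Lift an edge $e = xb$, with $x$ far, to $\widetilde G$, and explore from $x$ through $b$.
At a variable $y$, continue through all its constraints if the path from $x$ to $y$
has weight at most $3N$. Otherwise stop, and call $y$ \emph{terminal}.
The explored tree is finite by~\eqref{eq:girth}.
It never continues through a lift of the scope of $a$, because $x$ is far.
Summing the hypotheses over this tree gives
\[
  \varphi_e(\sigma_x) = \psi(\sigma)
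\]
for all its solutions with values in the sets $B$.
Here $\psi$ is a constant minus the sum of the homomorphisms at the terminal variables.

Let $Y$ be the algebra of solutions of the explored tree that take values in the lists,
and in $B_y$ at each terminal $y$. The map $\psi$ is a homomorphism on $Y$.
By Lemma~\ref{th:conflict}, $Y$ projects onto $L_x$.
The solutions with all values in $B$ absorb $Y$, so the graph of $\varphi_e$ absorbs
\[
  Z = \{ (\sigma_x, \psi(\sigma)) \mid \sigma \in Y \} \subseteq L_x \times \ZZ_p.
\]
Suppose that $Z$ contains $(v,u)$ and $(v,u')$ with $u \neq u'$.
Put each of them in turn in an argument of $t$ whose coefficient in $\ZZ_p$ is nonzero,
and a fixed point of the graph in all other arguments.
We obtain two points of the graph that differ only in their second coordinate,
which is absurd. So $Z$ is the graph of a homomorphism
$\tilde\varphi_e : L_x \to \ZZ_p$ that extends $\varphi_e$.

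Consider the flow equal to $\tilde\varphi_e$ on the edges of $G_0$ at far variables,
and to $0$ elsewhere. We have $B_x \absorbs L_x$ and $R_b^B \absorbs R_b^L$.
By~\eqref{eq:const}, the flow is balanced at every variable,
and at every constraint whose variables are all far.
It is nonzero on more than $s$ edges, which contradicts (S3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:det}]
For a set $J$ of constraints of $G_0$, let $\Sol(J)$ be the set of its solutions in
$\prod_x B_x$. We prove three statements by induction on $|J|$.
\begin{enumerate}
\item[(a)] $\Sol(J)$ projects onto each $B_x$.
\item[(b)] Let $\psi_x : B_x \to \ZZ_p$ be homomorphisms such that
$\psi = \sum_x \psi_x(\sigma_x)$ is constant on $\Sol(J)$.
Then there are homomorphisms $\varphi_{xb}$, for $b \in J$, such that each
$\sum_x \varphi_{xb}$ is constant on $R_b^B$ and each $\psi_x - \sum_b \varphi_{xb}$
is constant.
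\item[(c)] Let $C$ be simple and not isomorphic to any $\ZZ_p$.
Let $\alpha : B_y \to C$ and $\alpha' : B_z \to C$ be surjective homomorphisms with
$\alpha(\sigma_y) = \alpha'(\sigma_z)$ on $\Sol(J)$.
Then either $(y, \alpha) = (z, \alpha')$, or this identity holds on the $B$-relation of
some path of $J$ from $y$ to $z$.
\end{enumerate}
They are clear for $J = \emptyset$. Let $a \in J$ and $J' = J \setminus \{a\}$.
By~\eqref{eq:girth}, the variables of $a$ are distinct.

We claim that $\Sol(J')$ projects onto the product of the $B_x$ over the scope of $a$.
If not, apply Lemma~\ref{th:minimal} to a minimal set of coordinates where this fails.
In its first case, (b) gives homomorphisms that contradict Lemma~\ref{th:noflow}.
In its second case, (c) gives a live path between two variables of $a$.
Closing it through $a$ contradicts~\eqref{eq:girth}. This proves the claim.
So $\Sol(J)$ projects onto $R_a^B$ for each $a \in J$, and (a) follows.

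For (b), we may assume that $\psi$ is not constant on $\Sol(J')$, so it is onto $\ZZ_p$.
The joint range of $\psi$ and of the scope of $a$ on $\Sol(J')$ is not the full product.
By the claim, a minimal set of coordinates where this fails contains $\psi$.
Lemma~\ref{th:minimal} then gives homomorphisms $\varphi_{xa}$ such that
$\psi - \sum_x \varphi_{xa}$ is constant on $\Sol(J')$.
Their sum is constant on $R_a^B$, and we apply (b) for $J'$ to the difference.

For (c), put $u = \alpha(\sigma_y)$ and $u' = \alpha'(\sigma_z)$.
We may assume that $u$ and $u'$ differ somewhere on $\Sol(J')$.
Consider the joint range of $u$, $u'$ and the scope of $a$ on $\Sol(J')$.
By the claim and Lemma~\ref{th:minimal}, each minimal set of coordinates with a non-full
projection is a pair, in which $u$ or $u'$ is a homomorphic image of the other coordinate.

Suppose that $u$ is not the image of any variable of $a$.
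Then $u$ and the scope are jointly arbitrary, so $u'$ is the image of $u$
or of a variable of $a$. Fix the scope to a tuple of $R_a^B$.
Then $u' = u$ still takes every value. This rules out the second possibility,
and in the first it gives $u' = u$ on $\Sol(J')$, a contradiction.

Hence $u = \gamma(\sigma_x)$ and, by symmetry, $u' = \gamma'(\sigma_{x'})$ on $\Sol(J')$,
with $x, x'$ in the scope of $a$. On $R_a^B$ we have $\gamma(\sigma_x) = \gamma'(\sigma_{x'})$.
Also $x \neq x'$, since otherwise $\gamma = \gamma'$ and $u = u'$.
Concatenate the paths given by (c) for $J'$ with $x a x'$. This proves (c).

Statement (a) for $G_0$ is the theorem.
\end{proof}

\subsection{The Planted Model}

We now generate an instance together with its messages, in the spirit
of~\cite{CCKS19, CLR21}. Let $\pi$ be a fixed point at density $c$.
Take $n$ typical variables and $\Po(cn)$ typical constraints, all independent.
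The \emph{class} of a half-edge is the pair $\tau = (M, M')$ of its messages from variable
to constraint and from constraint to variable. On each side, the expected number of
half-edges of class $\tau$ is $n \lambda_\tau$, where
$\lambda_\tau = c \bar r \pi(M) \hat\pi(M')$.
Condition on the two sides having the same number $n_\tau$ of half-edges of each class,
and match them uniformly within classes. Let $\PP^*$ be the law of this labelled instance.
To compare it with $G(n,c)$, we order the edges at each variable of $G(n,c)$ uniformly.

\begin{lemma} \label{th:planted}
There is a constant $C$ such that $\PP^*(G, M) \leq C\, \PP(G(n,c) = G)$
for every labelled instance $(G,M)$.
Under $\PP^*$, we have $\sum_v e^{\deg v} \leq Cn$ whp,
and the instance converges locally, in probability, to the labelled tree.
\end{lemma}

\begin{proof}
Let $\mathcal M$ be the conditioning event and $k$ the number of classes with
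$\lambda_\tau > 0$. Given the sequence of relations, an instance with $m$ edges has
probability $n^{-m} / \prod_x (\deg x)!$ in $G(n,c)$.
In the planted construction before conditioning, $(G,M)$ has probability
\[
  \frac{e^{-c \bar r n} (c \bar r)^m}{\prod_x (\deg x)!}
  \prod_\tau \frac{(\lambda_\tau / c \bar r)^{n_\tau}}{n_\tau!}.
\]
Since $\sum_\tau \lambda_\tau = c \bar r$, it follows that
\[
  \frac{\PP^*(G,M)}{\PP(G(n,c) = G)}
  = \frac{\prod_\tau \PP(\Po(n \lambda_\tau) = n_\tau)}{\PP(\mathcal M)}.
\]
The numerator is $O(n^{-k/2})$. The event $\mathcal M$ says that a sum of $n$ independent
copies of a vector of $\ZZ^k$ vanishes. This vector is centered, has finite variance,
and is $0$ with positive probability. The local limit theorem, on the lattice that it
generates, gives $\PP(\mathcal M) = \Omega(n^{-k/2})$. This proves the first claim.

Before conditioning, the nodes are independent and $e^{\deg v}$ has all its moments.
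A deviation of order $n$ in $\sum_v e^{\deg v}$, or in the number of nodes with given
relation and messages, thus has probability smaller than any power of $n$.
It stays unlikely given $\mathcal M$. Local convergence then follows by the usual
exploration of a configuration model.
\end{proof}

\begin{lemma} \label{th:sparse}
Suppose that $\rho(\pi) < 1$. For every $K$ there is $\eta > 0$ such that, under $\PP^*$,
{\rm (S1)} holds with $s = \eta n$ with probability bounded away from $0$.
Moreover, whp every ball of radius $K$ meets $o(n)$ edges.
\end{lemma}

\begin{proof}
Condition on the nodes, assumed typical as in Lemma~\ref{th:planted}.
A prescribed set of at most $2 \eta n$ edges is present with probability at most the
product of their factors $(n_\tau - 2 \eta n)^{-1}$.
Fix two half-edges, and sum this product over all possible live paths of length $j$
between them. The sum is bounded by a finite transfer matrix that crosses one inner node
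at a time. Its state is the type of the current half-edge and the relation composed so far,
which must not be a product. As $n \to \infty$ and $\eta \to 0$, this matrix tends to the
one that counts live paths in the labelled tree, whose spectral radius is below $1$.
For small $\eta$ the sum is therefore at most $C \xi^j / n$, with $\xi < 1$.
Here and below, $C$ denotes constants independent of $\eta$.

It suffices to consider connected leafless graphs.
One with $k$ pieces and cyclomatic number $\beta$ has $u = k - \beta + 1$ nodes that are
ends of pieces. Choose a set $A$ of $u$ nodes, of total degree $\deg A$, and $k$ pairs of
half-edges at these nodes. The number of choices is at most
\[
  \sum_{|A| = u} \frac{(\deg A)^{2k}}{k!}
  \leq \frac{(2k)!}{k!} \sum_{|A| = u} e^{\deg A}
  \leq \frac{(2k)!\, (Cn)^u}{k!\, u!}.
\]
Each pair is joined by a piece at a cost $C/n$.
So the expected number of these graphs, with at most $2 \eta n$ edges,
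is at most $C^k (k/n)^{\beta - 1}$.
Summing over $\beta \geq 2$ and $k \leq \min(K \beta, 2 \eta n)$ gives at most
\[
  \sum_{\beta \geq 2} K \beta \bigl( C^{2K} \min(K \beta / n, 2 \eta) \bigr)^{\beta - 1},
\]
which tends to $0$ if $\eta$ is small.

For $\beta = 1$, the expected number of cycles of weight at most $K$ is bounded by a
constant $\lambda$. Those longer than $\Lambda$ contribute an amount that tends to $0$ as
$\Lambda \to \infty$. By the method of moments, the number of the others is asymptotically
Poisson, with mean at most $\lambda$.
So (S1) holds with probability at least $e^{-\lambda} - o(1)$.

Finally, suppose that a ball of radius $K$ meets $\Omega(n)$ edges.
It then has $\Omega(n)$ nodes, each with a ball of radius $2K$ of size $\Omega(n)$.
In the labelled tree all balls are finite, because $\rho(\pi) < 1$.
This contradicts local convergence.
\end{proof}

\subsection{Counting Dependencies}

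Fix a prime $p \leq q$ and a fixed point $\pi$.
Let $\Phi^*$ be the maximum of $\Phi$ over the linear fixed points.
This set is compact and contains the family of zero spaces, so $\Phi^* \geq 0$.
For a family $X$ of subspaces $X_e \subseteq V_e$ on an instance $G$, put
\[
  \Phi_G(X) = \sum_v \dim \Bigl( E_v \cap \prod_{e \ni v} X_e \Bigr) - \sum_e \dim X_e.
\]
Counting unknowns and equations gives $\dep_p(G) \geq \Phi_G(X)$.

\begin{lemma} \label{th:lower}
Let $G_n$ be instances with lists, with $n$ variables and $\sum_v e^{\deg v} = O(n)$.
If they converge locally to $\TT$ with the lists given by $\pi$, then
$\liminf \dep_p(G_n)/n \geq \Phi^*$.
\end{lemma}

\begin{proof}
The argument is a form of the exactness of linear relaxations for submodular
problems~\cite{TZ12}. A linear fixed point $\nu$ defines subspaces on the directed edges
of the labelled tree, as $\pi$ defines messages. The resulting tree is
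unimodular~\cite{AL07}, since the two sides of an edge are independent given its messages.
Let $X_e$ be the intersection of the two subspaces on $e$.
Then $X_e = \pr_e Z_v$ for both ends $v$, and $E_v \cap \prod_e X_e = Z_v$.
So the mean value of $\Phi_\TT(X)$ per variable is $\Phi(\nu)$.

Attach to each node $v$ of $G_n$ the conditional law of $(X_e)_{e \ni v}$ in the tree,
given the neighborhood of $v$ up to depth $\ell$, with its lists.
Use any law if this neighborhood has probability $0$.
By martingale convergence, the two laws obtained for $X_e$ are close on average
when $\ell$ is large.

Take a large number $d$ of copies of each node, and distribute subspaces among them
according to these laws, up to rounding. Above each edge, match the copies of its two ends
so that their subspaces agree as often as possible. Put $X_e = 0$ where they disagree.
For any $\varepsilon > 0$, this yields a $d$-fold cover $G'$ of $G_n$ with
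$\Phi_{G'}(X) \geq dn (\Phi(\nu) - \varepsilon)$.

Pull $X$ back to the $d!$-fold cover $G''$ whose fibers are the orderings of the fibers
of $G'$. The symmetric group acts on $G''$, transitively on each fiber. We have
\[
  \Phi_{G''}(X + X') + \Phi_{G''}(X \cap X') \geq \Phi_{G''}(X) + \Phi_{G''}(X'),
\]
so $\Phi_{G''}$ has a largest maximizer. It is invariant under the group,
so it comes from a family on $G_n$. Hence $\dep_p(G_n) \geq n (\Phi(\nu) - \varepsilon)$.
\end{proof}

The converse uses the following union bound.

\begin{lemma} \label{th:union}
Suppose that a random structure is revealed in at most $Cn$ steps.
For each of at most $e^{Cn}$ parameters, let an event be decided at each step.
For every $\gamma > 0$ there is $\delta > 0$ such that whp, for all parameters,
fewer than $\gamma n$ events occur whose probability given the past was at most $\delta$.
\end{lemma}

\begin{proof}
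The probability of failure is at most $e^{Cn} 2^{Cn} \delta^{\gamma n}$.
\end{proof}

\begin{lemma} \label{th:upper}
Under $\PP^*$, whp $\dep_p(G) \leq n \Phi^* + o(n)$.
\end{lemma}

\begin{proof}
Condition on typical nodes, and fix $\varepsilon > 0$.
Build the matching of each class by adding uniform pairs, but stop when
$\lfloor \varepsilon n_\tau \rfloor$ half-edges remain on each side. Call these \emph{loose}.
For a set $A$ of loose half-edges, let $Y(A) \subseteq \prod_v E_v$ consist of the families
that agree on matched half-edges and vanish on the loose ones outside $A$. Then
\[
  \dep_p(G) \leq \dim Y(A) + O(\varepsilon n).
\]
For loose $h$, put $U_h(A) = \pr_h Y(A \cup \{h\})$.
Let $A$ consist of $T$ independent uniform loose half-edges,
with $T$ uniform in $\{1, \ldots, T_0\}$.
In this proof, $o(1)$ and whp refer to $n \to \infty$ followed by $T_0 \to \infty$.

\emph{Pinning.} This step is the linear pinning argument of~\cite{ACGM20, CEGHR20}.
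Let $h_1, \ldots, h_j$ be further uniform loose half-edges.
The projection of $Y(A \cup \{h_1, \ldots, h_j\})$ on them contains $\prod_i U_{h_i}(A)$.
Its dimension is $\sum_i \dim U_{h_i}(A \cup \{h_1, \ldots, h_{i-1}\})$.
The mean of $\dim U_h(A)$ is nondecreasing in $T$ and at most $q$.
So the projection equals $\prod_i U_{h_i}(A)$, except with probability
$O(j^2/T_0) + o(1)$. This holds for any partial matching with $\Omega(n)$ loose half-edges.

\emph{The fixed point equation.}
Let $\nu_{\bar\theta}$ be the empirical law of $U_h(A)$ over the loose $h$ of type $\theta$.
Delete two uniform nodes $v, v'$, so that their partners become loose.
Given what remains, the partners are uniform among the loose half-edges of the required
types, and each type has positive frequency.
Whp, $A$ can be coupled with a sample from the remaining structure.
Apply the pinning step there, to the partners and one more uniform loose half-edge.
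It has the following consequences whp.
\begin{itemize}
\item The deletion changes $\nu$ by $o(1)$. The spaces received by $v$ and $v'$ from their
partners are thus asymptotically independent, with laws given by $\nu$.
A loose half-edge of $v$ or $v'$ receives the zero space.
\item The projection of $Y(A)$ on the half-edges of $v$ and $v'$ is $Z_v \times Z_{v'}$,
computed from these spaces.
\item For a loose half-edge $h$ of $v$, the space $U_h(A)$ is the space $U'_h$ sent by $v$.
\end{itemize}
Asymptotically, each half-edge of $v$ and $v'$ is loose independently with probability
$\varepsilon$. Since we used two nodes, Chebyshev's inequality turns these statements into
statements on averages over all nodes.
So $\nu$ satisfies the linear fixed point equation up to $O(\varepsilon) + o(1)$.
Put $X_h = \pr_h Y(A)$. Then
\begin{equation} \label{eq:bethe}
  \sum_v \dim \Bigl( E_v \cap \prod_h X_h \Bigr) - \sum_{\text{matched } e} \dim X_e
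  = n \bigl( \Phi(\nu) + O(\varepsilon) + o(1) \bigr),
\end{equation}
and $Y(A)$ projects onto $X_h \times X_{h'}$ for all but $o(n^2)$ pairs of half-edges.

\emph{Counting.}
For an arbitrary family $(X_h)$, start from $\prod_v (E_v \cap \prod_h X_h)$ and impose
the equalities of the matched pairs in the order of their creation.
Call a step \emph{bad} if the current space does not project onto $X_h \times X_{h'}$,
where $h h'$ is the new pair.
There are $e^{O(n)}$ families, so Lemma~\ref{th:union} applies.
For the family $X$ above, the current space always contains $Y(A)$,
and each step chooses among $\Omega(\varepsilon^2 n^2)$ pairs.
So each step is bad with conditional probability $o(1)$, and only $o(n)$ steps are bad.
Every other step lowers the dimension by $\dim X_e$.
Thus $\dim Y(A)$ exceeds~\eqref{eq:bethe} by at most $o(n)$.
Let $\varepsilon \to 0$. By compactness and continuity, $\Phi(\nu) \leq \Phi^* + o(1)$.
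\end{proof}

\subsection{Below the Threshold}

\begin{proof}[Proof of Theorem~\ref{th:main}(ii)]
Choose $c < c_2 < c_1$ with an admissible fixed point $\pi$ at density $c_1$.

\emph{Making the paths subcritical.}
In the labelled tree at density $c_1$, cut each constraint independently with probability
$1 - c_2/c_1$. Replace it, at each of its variables, by the unary constraint equal to the
message that it sent. The component of the root is the labelled tree of a new model.
This model has the constraints of $\mu$ at density $c_2$, and unary constraints of law
$\hat\pi$ at density $(c_1 - c_2) \bar r$.
The new relations are closed sets, so the language is still Taylor.
The law $\pi$ is still a fixed point, and now $\rho(\pi) \leq c_2/c_1 < 1$.

It is still local. Indeed, the root list is a function of the new tree and of the discarded
branches, and it is independent of these branches given the new tree.

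It still has $\Phi^* = 0$ for every $p$. Indeed, by Lemma~\ref{th:upper}, the planted
instance at density $c_1$ has $\dep_p = o(n)$. Cutting constraints as above does not
increase $\dep_p$, and Lemma~\ref{th:lower} applies to the result.
From now on we work in the new model.

\emph{Good labellings.}
Let $\eta$ be given by Lemma~\ref{th:sparse}.
Since $\pi$ is local, there is a rule that guesses the messages on an edge from a bounded
unlabelled neighborhood, and that errs on at most $\eta n$ edges whp under $\PP^*$.
Let $\varepsilon_n \to 0$ slowly. Call a labelling with nonempty closed messages and lists
\emph{good} if
\begin{itemize}
\item it differs from this guess on at most $\eta n$ edges,
\item (S1) holds with $s = \eta n$,
\item every ball of radius $K$ meets at most $\varepsilon_n n$ edges, and
  $\dep_p \leq \varepsilon_n n$ for all primes $p \leq q$.
\end{itemize}
By Lemmas~\ref{th:sparse} and~\ref{th:upper}, the planted labelling is good with probability
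bounded away from $0$.

\emph{An instance has at most one good labelling.}
Suppose that two good labellings differ. They do so on a set of at most $2 \eta n$ edges.
A message on which they differ is computed from an input on which they differ.
So this set contains a leafless subgraph; let $H$ be the largest one.
If a differing message enters a node of $H$, then its edge lies on a two-sided infinite
non-backtracking walk of the set, so it belongs to $H$.

The inner nodes of a segment of $H$ therefore receive the same messages from outside $H$
in both labellings. It follows that the segment splits into an initial part where the
forward messages differ and a final part where the backward messages differ.
The relation of each trimmed part sends two sets to distinct nonempty images,
so it is not a product. Thus $w(H) \leq 18 \beta(H)$, which contradicts (S1).

By Lemma~\ref{th:planted}, a random instance $G$ of the new model therefore has a good
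labelling with probability bounded away from $0$.

\emph{Thinning.}
Fix such an instance. Obtain $G_0$ by keeping each constraint independently with
probability $c/c_2$. Consider the flows balanced outside a given ball of radius $K$.
Those that vanish on the edges meeting the ball are dependencies,
so they all form a space of dimension at most $(q+1) \varepsilon_n n$.
Over all balls and primes, there are thus $e^{o(n)}$ such flows.
One that is nonzero on more than $\eta n$ edges vanishes outside $G_0$ with probability
at most $(c/c_2)^{\eta n / r}$.
So (S3) holds whp, and $G_0$ is then satisfiable by Theorem~\ref{th:det}.
Without its added unary constraints, $G_0$ has the law of $G(n,c)$.
\end{proof}

\subsection{Above the Threshold}

The language is now arbitrary. Let $0 < c_0 < c_1$, and suppose that $G(n,c_1)$ is
satisfiable with probability at least $\kappa > 0$ for infinitely many $n$.
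We construct an admissible fixed point at some density $c \in [c_0, c_1]$.
Taking $c_0 > c_*$ then proves Theorem~\ref{th:main}(i). We pass to subsequences freely.

Given sets $L_x$, a tuple of variables is \emph{free} for a set of assignments
if this set projects onto the product of the corresponding $L_x$.

\begin{lemma} \label{th:cavity}
There are a density $c \in [c_0, c_1]$, a local fixed point $\pi$ at that density, and
instances $G_n$ with nonempty sets $S_n$ of solutions, such that, with $L_x = \pr_x S_n$,
\begin{itemize}
\item $G_n$ with the lists $L_x$ converges locally to $\TT$ with the lists given by $\pi$,
\item for each $j$, all but $o(n^j)$ of the $j$-tuples of variables are free for $S_n$.
\end{itemize}
The $G_n$ can be required to have, for large $n$, each of countably many properties
that hold whp uniformly over densities in $[c_0, c_1]$.
\end{lemma}

\begin{proof}
\emph{Choice of the density.}
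Let $y_1, y_2, \ldots$ be independent uniform variables.
For $\omega \in D^T$, let $P_x^\omega(G)$ be the set of values of $x$ in the solutions of $G$
that give the values $\omega$ to $y_1, \ldots, y_T$. This set is closed.
With $a$ a new random constraint and $G = G(n,c)$, put
\[
  I_T(c) = \EE \sum_{\omega \in D^T} \sum_x
  \bigl| P_x^\omega(G) \setminus P_x^\omega(G + a) \bigr|.
\]
The derivative of $\EE \sum_{\omega, x} |P_x^\omega(G)|$ in $c$ is $-n I_T(c)$,
so $\int I_T(c)\, dc \leq q^{T+1}$.
Consider the sum of the $I_T$ with weights $(2q)^{-T}$.
It shows that there are $c_n \in [c_0, c_1]$ and constants $C_T$ with $I_T(c_n) \leq C_T$
for all $T$ and $n$. We may assume that $c_n \to c$. Let $G = G(n, c_n)$.

\emph{Stability.}
Let $F$ be a fixed forest of constraints, placed on uniform variables,
and let $z$ be a uniform variable. For fixed $T$, we claim that whp
\begin{equation} \label{eq:stable}
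  P_z^\omega(G + F) = P_z^\omega(G) \quad \text{for all } \omega \in D^T.
\end{equation}
Call a constraint \emph{pivotal} if deleting it changes one of these sets.
Adding $F$ one constraint at a time, it suffices to show that whp a given constraint of $F$
is not pivotal in $G + F$. Root the components of $F$.
By the Mecke formula~\cite{LP17}, this probability is at most a constant times the expected
number of copies of $F$ in $G$, at uniform roots, in which the given constraint is pivotal.
The expected number of pivotal constraints of $G$ is at most $c_1 C_T$.
So whp none is at bounded depth from the roots.
The number of copies is uniformly integrable, and~\eqref{eq:stable} follows.

\emph{Pinning.}
This is a version for supports of the pinning of~\cite{Mon08, CKPZ18}.
If $G$ is satisfiable, fix $y_1, y_2, \ldots$ in turn, each to its first value that is still
possible, in an independent uniform order on $D$.
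Let $P_x^T$ be the set of possible values of $x$ after $T$ steps.
If $G$ is unsatisfiable, put $P_x^T = \emptyset$.
We may assume that, for $x$ uniform, $\EE |P_x^T|$ tends to some $s_T$.
The sequence $s_T$ decreases to a limit $s_\infty$.

Suppose that after $T$ steps the tuple $(y_{T+1}, \ldots, y_{T+j})$ is not free
with respect to the sets $P^T$.
Then, with probability at least $q^{-j}$, one of its variables loses a value
before its turn comes. So a uniform $j$-tuple fails to be free with probability at most
$j q^j (s_T - s_{T+j}) + o(1)$.

Let $T_n \to \infty$ slowly. Let $S_n$ be the set of solutions left after $T_n$ steps,
$L_x$ its projections, and $\pi_n$ their empirical law.
Then $\EE |L_x| \to s_\infty$, and uniform tuples are free whp.
Also~\eqref{eq:stable} holds for $T_n$. In particular, whp adding $F$ changes neither
satisfiability nor the pinned values, and changes $\pi_n$ by $o(1)$.

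\emph{The fixed point.}
Explore $G$ to depth $\ell$ from two uniform variables, and condition on the shape $F$ of
the resulting forest. Then $G$ is distributed as $G^\circ + F$. Here $F$ is placed uniformly,
and $G^\circ$ is a copy of $G$ conditioned on the variables of $F$ at depth less than $\ell$
being isolated. This event has probability bounded away from $0$, so the conclusions above
hold for $(G^\circ, F)$. The proportion of isolated variables is concentrated,
so the law of $G^\circ$ is within $o(1)$ of that of $G$.

On the event that $G$ is satisfiable, whp the variables at depth $\ell$ are therefore free
in $G^\circ$, and their lists in $G^\circ$ are asymptotically independent with law $\pi_n$.
The lists of $G$ on $F$ are computed from them by Warning Propagation.
Since we used two roots, the empirical law of the neighborhoods of depth $\ell$, with their
lists, is whp close to that of $\TT$ with independent messages of law $\pi_n$ at depth $\ell$.
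For $\ell = 1$ this gives $\pi_n - \WP_c(\pi_n) \to 0$.
We may assume that the law of $\pi_n$, given satisfiability, converges.
Its limit is the law of a random fixed point $\pi$.

\emph{Locality.}
Let $x$ be uniform. A constraint has \emph{level} $\ell$ if the least depth of its
variables, seen from $x$, is $\ell$.
Let $\mathcal F_\ell$ contain all the randomness except the constraints of level $\ell$.
Given $\mathcal F_\ell$, these form a Poisson process.
The Poincar\'e inequality for Poisson processes~\cite{LP17} bounds the variance of a
function by the integral of its squared increment under the addition of one point.
The levels are disjoint, so
\[
  \sum_\ell \sum_{\omega \in D^T} \sum_{v \in D}
  \EE \Var \bigl( \mathbf 1_{v \in P_x^\omega} \mid \mathcal F_\ell \bigr) \leq c_1 C_T.
\]
Given $\Lambda$, there is thus $\ell \leq \Lambda$ such that $\mathcal F_\ell$ predicts all
the sets $P_x^\omega$ with probability of error at most $2 c_1 C_T / \Lambda$.
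By stability, it predicts the pinned values whp.
So it predicts $L_x$ with probability of error at most
$2 c_1 C_T / \Lambda + s_T - s_\infty + o(1)$.

Now apply the previous step with depth $\ell + 1$. On the event of satisfiability,
the law of $L_x$ given $\mathcal F_\ell$ is asymptotically that of the root list given
the tree to depth $\ell$. Two independent copies differ with probability at most twice
the probability of error. Hence
\[
  \kappa\, \EE\, d_\Lambda(\pi) \leq 4 c_1 C_T / \Lambda + 2 (s_T - s_\infty).
\]
Let $\Lambda \to \infty$ and then $T \to \infty$. We find that $\pi$ is almost surely local.
Choose a local fixed point in the support of its law.
A diagonal choice of outcomes gives the required $G_n$ and $S_n$.
\end{proof}

We require of the $G_n$ three properties that hold whp.
The first is $\sum_v e^{\deg v} = O(n)$.
The second is the conclusion of Lemma~\ref{th:union}, as used in the next proof.
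The third is the standard first moment bound on small subgraphs: for each $\gamma > 0$
there is $\eta > 0$ such that
\begin{equation} \label{eq:small}
  \text{every set of $k \leq \eta n$ nodes spans at most $(1 + \gamma) k$ edges.}
\end{equation}
The last two lemmas show that $\pi$ is admissible, and so complete the proof of
Theorem~\ref{th:main}.

\begin{lemma}
The fixed point of Lemma~\ref{th:cavity} has $\Phi^* = 0$ for every prime $p \leq q$.
\end{lemma}

\begin{proof}
Reveal the constraints in order. For an arbitrary family of lists, call a constraint
\emph{bad} if its scope is not free for the assignments that respect the lists and satisfy
the earlier constraints. There are $2^{qn}$ families, so Lemma~\ref{th:union} applies.
For the lists of Lemma~\ref{th:cavity}, these assignments always include $S_n$.
So each constraint is bad with conditional probability $o(1)$, and only $o(n)$ are bad.

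Take a nonzero dependency, and let $a$ be the last constraint at which it is nonzero.
Summing the balance conditions shows that $\sum_x \varphi_{xa}(\sigma_x)$ is constant on
the assignments that respect the lists and satisfy the earlier constraints. So $a$ is bad.
A dependency is therefore determined by its values at the bad constraints,
and $\dep_p(G_n) = o(n)$. We conclude by Lemma~\ref{th:lower}.
\end{proof}

\begin{lemma}
The fixed point of Lemma~\ref{th:cavity} has $\rho(\pi) \leq 1$.
\end{lemma}

\begin{proof}
We count trifurcations, as Burton and Keane do~\cite{BuK89}.
A \emph{state} is a triple $(a, x, B)$, where $xa$ is an edge and $B$ is a nonempty proper
subset of $L_x$. Draw an arc from $(a,x,B)$ to a state $(b,y,B')$ if $a x b y$ is
non-backtracking and $B'$ is the set of values of $y$ in the tuples of $R_b^L$
whose value at $x$ lies in $B$.

\emph{Few trifurcations.}
If a directed walk leads from $(a,x,B)$ to $(b,y,B')$, then $\sigma_x \in B$ implies
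$\sigma_y \in B'$ on $S_n$, so $(x,y)$ is not free.
Hence all strongly connected components have $o(n)$ states.
Fix $\gamma > 0$, and take $\eta$ as in~\eqref{eq:small}.
Order the components topologically, and gather them into a bounded number of consecutive
groups of at most $\eta n / 2$ states. The index $g$ of the group is nondecreasing along arcs.
Let $H_i$ be the subgraph induced by the nodes that occur in the states of group $i$.
Then $|H_i| \leq \eta n$ and $\sum_i |H_i| \leq Cn$, with $C$ independent of $\gamma$.

Call a node a \emph{$j$-center} if, in some $H_i$, three non-backtracking walks with $j$
edges leave it by distinct edges. Repeatedly delete all the nodes of degree at most $1$
from $H_i$. In one of the first $j$ rounds, at most $|H_i| / j$ nodes are deleted.
Just before this round, the $j$-centers of $H_i$ still have degree at least $3$.
Sum $\deg - 2$ over the remaining nodes and use~\eqref{eq:small}.
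It follows that the total number of $j$-centers is at most $2 C (\gamma + 1/j) n$.

Pass to a local limit of $G_n$ with the marks $g$. It is a unimodular marking of the
labelled tree; the messages are functions of the tree because $\pi$ is local.
In this limit, the nodes from which three disjoint rays leave within a single $H_i$
have density at most $2 C \gamma$.

\emph{Many trifurcations.}
Suppose that $\rho(\pi) > 1$. With probability $e^{-2 c \bar r}$, independently of its
relation, a path of the tree has no other constraint at its two ends.
If it is also live, then its $L$-relation is not full, so it carries a directed walk of states.
Let the \emph{kind} of a state consist of $B$ and of the two messages on its edge.
The descendants of a state form a branching process with finitely many kinds,
and its mean matrix has spectral radius at least $\rho(\pi)$.
So there are a kind and an integer $j$ such that a state of this kind has on average
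$m > 1$ descendants of the same kind in generation $j$.

Consider only states of this kind, and write $u \Rightarrow u'$ for this relation of descent.
Followed forward and backward from $u$, it defines two independent Galton--Watson processes
with finite variance. Both have mean $m$, by the mass transport principle~\cite{AL07}.
Let $W^+(u)$ and $W^-(u)$ be their martingale limits, which have mean $1$.
Send the mass $W^-(u) W^+(u') / m$ from $u$ to $u'$ whenever $u \Rightarrow u'$.
Each $u$ sends and receives the same total, $W^-(u) W^+(u)$.
By mass transport, the mean of $g(u') - g(u)$ weighted by this mass is zero.
Since $g(u') \geq g(u)$, equality holds whenever the mass is positive.

With positive probability, $W^-(u) W^+(u) > 0$. Then all the descendants of $u$ with
$W^+ > 0$, and the states between them, belong to the group of $u$.
They form infinitely many rays, so three disjoint rays leave some node within one $H_i$.
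The nodes obtained in this way are defined without reference to $g$.
By unimodularity they have a positive density, which does not depend on $\gamma$.
This is a contradiction when $\gamma$ is small.
\end{proof}

\section{Conclusion}

One formula gives the satisfiability threshold of every tractable random CSP.
Once the variables have been given suitable lists, the only obstructions are supercritical
chains of implications and overdetermined linear systems.
The transitions studied in~\cite{PR15} are the case where every path carries an implication.

We have not determined the limiting probability of satisfiability below $c_*$,
nor the critical window. When the threshold is reached because $\rho(\pi)$ increases
continuously to $1$, it is natural to expect a window of width $n^{-1/3}$ in the density,
as in~\cite{PR15}. Finding its scaling function for all tractable languages is an open problem.

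\end{document}
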